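\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\ev}{\mathcal{E}}
\newcommand{\SLE}{$SLE_{8/3}$}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\title{Values of pivot exponents:\\ Reflections and rotations of $SLE_{8/3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute exponents for the probability that a continuum planar
self-avoiding walk remains self-avoiding when one of its halves is moved
by an isometry. In terms of the ratio of length scales, the exponent is
$(9-\sqrt{34})/12$ for a reflection and $2/3$ for a half-turn. We also
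treat all finite groups of isometries, and bound the exponent of any
rotation from below. Under the usual identification of the self-avoiding
walk with \SLE, these results predict the values
$(9-\sqrt{34})/16=0.198\ldots$ and $1/2$ for the corresponding acceptance
exponents of the pivot algorithm, which Madras and Sokal measured in 1988.
The proof folds the plane by the isometry, and then combines a
universality argument with an eigenvalue computation.
\end{abstract}

\section{Introduction}

Lawler, Schramm and Werner \cite{LSW3} found the half-plane Brownian
intersection exponents for all non-negative weights. Their method consists
of an eigenvalue computation for $SLE$, followed by a universality
argument. Here that method is applied to a question which they do not
consider, namely the acceptance rate of the pivot algorithm.

We start with the lattice problem. In a pivot move, one picks a site of an
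$N$-step self-avoiding walk and applies a lattice symmetry $g$, centered at
that site, to the rest of the walk. The move is accepted if the result is
self-avoiding. Madras and Sokal \cite{MS} observed that for a uniform walk
on $\Z^2$ the acceptance probability decays like $N^{-p}$, with $p$ close
to $0.19$. They also observed that the exponent depends on $g$: it is
roughly $0.16$ for quarter-turns, $0.20$ for reflections and $0.5$ for the
half-turn. The exponent $p$ enters the cost of the algorithm; see
\cite{Ke,Cl}. Treating the two halves of the walk as independent would give
$p=11/32$ for every $g$. This is wrong, because the halves are already
conditioned to avoid each other. I know of no earlier derivation of the
correct values, even a heuristic one.

We study this question for \SLE, which was identified in \cite{LSWsaw} as
the only possible conformally covariant scaling limit of the self-avoiding
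walk. Let $\eta_1,\eta_2$ be independent radial \SLE\ curves in the unit
disk $\D$, from $x_1,x_2\in\partial\D$ to $0$. They represent the two
halves of the walk, and $0$ is the pivot. For any curve $\eta$, let
$\eta^r$ denote $\eta$ stopped when it first reaches the circle of radius
$r$ about $0$. If $G$ is a finite set of linear isometries which contains
the identity, put
$$
\ev_G(r):=\bigl\{\eta_1^r\cap g(\eta_2^r)=\emptyset
\text{ for all } g\in G\bigr\},
\qquad
\ev(r):=\bigl\{\eta_1^r\cap\eta_2^r=\emptyset\bigr\}.
$$
Conditioning on $\ev(\epsilon)$ makes the two halves avoid each other down
to the scale $\epsilon$. Thus $\P[\ev_G(r)\mid\ev(\epsilon)]$ is the
probability that each move in $G$ is accepted, when collisions are tested
down to the scale $r$.

We shall prove the following two theorems.

\begin{theorem}\label{main}
Let $G$ be a finite group of linear isometries, and let $n$ be the number
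of rotations in $G$, including the identity. Suppose that
$x_1\notin Gx_2$. Then, uniformly for small $r$ and $0<\epsilon\le r$,
$$
\P\bigl[\ev_G(r)\bigm|\ev(\epsilon)\bigr]\asymp r^{\zeta(G)},
$$
where
$$
\zeta(G)=
\begin{cases}
\dfrac{2(n-1)}3&\text{if $G$ contains no reflection,}\\[3mm]
n\,\dfrac{17-\sqrt{34}}{12}-\dfrac23&\text{otherwise.}
\end{cases}
$$
In particular, the exponent of a single reflection is $(9-\sqrt{34})/12$,
and that of the half-turn is $2/3$.
\end{theorem}

\begin{theorem}\label{rot}
Let $G$ consist of the identity and the rotation by $\theta\in(0,\pi]$, and
suppose that $x_1\notin Gx_2$. Then, for small $r$ and $0<\epsilon\le r$,
$$
\P\bigl[\ev_G(r)\bigm|\ev(\epsilon)\bigr]
\le C\,r^{\frac23\cdot\frac{\theta}{2\pi-\theta}}.
$$
\end{theorem}

An $N$-step walk is expected to have diameter of order $N^{3/4}$, so the
lattice problem corresponds to $r=\epsilon=N^{-3/4}$. The theorems
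therefore predict
$$
p_{\rm reflection}=\frac{9-\sqrt{34}}{16}=0.19806\ldots,\qquad
p_{\pi}=\frac12,\qquad p_{2\pi/3}\ge\frac14,\qquad p_{\pi/2}\ge\frac16 ,
$$
where the last three subscripts are angles of rotation. The exponent of the
whole algorithm is the smallest exponent among its moves. On the hexagonal
lattice, the non-trivial symmetries fixing a site are three reflections and
the rotations by $\pm2\pi/3$, so the predicted exponent is exactly
$(9-\sqrt{34})/16$. On $\Z^2$, it lies between $1/6$ and
$(9-\sqrt{34})/16$.

Two points are not settled here. First, the theorems are statements about
\SLE, and the passage to lattice walks is not proved. The lattice values
above have the same status as the predictions of \cite{LSWsaw}. Second,
for a single rotation by an angle other than $\pi$, we obtain only a bound.

The closest earlier work that I know is Beffara's study \cite{Be} of
pivoting points of planar Brownian motion. He introduced exponents for the
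event that one Brownian path avoids rotated copies of another, and used the
map $z\mapsto z^n$ to treat roots of unity. We use that map too. However, it
preserves the law of a Brownian path and does not preserve that of \SLE.
As I recall it, the factor $2\pi/(2\pi-\theta)$ behind Theorem \ref{rot}
also appears there, in a conjecture for Brownian motion.

Here is the idea of the proof. The event $\ev_G(r)$ says that the images of
the two curves in the quotient $\D/G$ are disjoint. These images have
self-crossings and are not $SLE$ curves. But the universality argument of
\cite{LW,LSW3} uses only the probability that a random set avoids a fixed
set. By conditioning first on one set and then on the other, one may replace
each by any model with the same avoidance probabilities. We show that
folding \SLE\ along a mirror gives a one-sided restriction set of exponent
$5/16$, which is half of the usual boundary exponent $5/8$. This explains
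the irrational number in Theorem \ref{main}: in the notation of \cite{LSW3},
$$
\frac{17-\sqrt{34}}{12}=\tilde\xi\Bigl(\frac5{16},\frac5{16}\Bigr).
$$

Section \ref{sder} contains the eigenvalue computation. Section \ref{sstop}
shows that it does not matter exactly where the curves are stopped.
The replacements are carried out in Section \ref{suniv}.

\section{Notations and terminology}\label{snot}

The letters $c,C$ denote positive constants, and $f\asymp g$ means
$cg\le f\le Cg$. Unless stated otherwise, the constants may depend on $x_1$,
$x_2$ and $G$. They never depend on $r$ or $\epsilon$, and $r$ is always
assumed to be small. Write $B_r:=\{|z|<r\}$, let $\HH$ be the upper
half-plane, and set $f_G(r):=\P[\ev_G(r)]$.

An \emph{obstacle} is a non-empty compact set
$A\subset\overline\D\setminus\{0\}$ such that $A\cup\partial\D$ is
connected. The component $D_A$ of $\D\setminus A$ containing $0$ is then
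simply connected. Let $\Phi_A:D_A\to\D$ be the conformal map with
$\Phi_A(0)=0$ and $\Phi_A'(0)>0$. For $x\in\partial\D\setminus A$, the
derivative $\Phi_A'(x)$ is defined by Schwarz reflection if
$x\in\partial D_A$, and is set equal to $0$ otherwise. By the Koebe and
Schwarz estimates,
\begin{equation}\label{koebe}
1/4\le \dist(0,A)\,\Phi_A'(0)\le1 .
\end{equation}

Radial \SLE\ is a simple curve which meets $\partial\D$ only at its starting
point. For this, for the Beurling estimate, and for Brownian excursions,
see \cite{La}. We use four further published results.

\medskip\noindent
{\bf (A) Radial restriction} \cite{La,Wu}. If $\eta$ is radial \SLE\ from
$x$ and $A\not\ni x$ is an obstacle, then
\begin{equation}\label{rest}
\P[\eta\cap A=\emptyset]=\Phi_A'(0)^{5/48}\,|\Phi_A'(x)|^{5/8}.
\end{equation}
Conditionally on this event, $\eta$ is radial \SLE\ in $D_A$.

\medskip\noindent
{\bf (B) The radial derivative exponent} \cite[Lemma 3.2]{LSW2}. Let $g_t$
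be the Loewner maps of radial \SLE\ from $x$, with $g_t'(0)=e^t$. With
absolute constants, for $t\ge1$ and $y\in\partial\D\setminus\{x\}$,
$$
\E\bigl[|g_t'(y)|^{5/8}\bigr]\asymp e^{-9t/16}\,|x-y|^{3/4}.
$$

\medskip\noindent
{\bf (C) Chordal restriction} \cite{LSWr,Vi}. Let $\chi$ be chordal \SLE\ and
let $e$ be a Brownian excursion, both in $\HH$ from $b$ to $\infty$. If
$A\subset\overline\HH\setminus\{b\}$ is compact and $A\cup\R$ is connected,
then
$$
\P[\chi\cap A=\emptyset]=\P[e\cap A=\emptyset]^{5/8}.
$$
By monotone convergence, this extends to countable unions of such sets.

\medskip\noindent
{\bf (D) One-sided restriction} \cite{LSWr,W2}. Let $a>0$, and set
$$
w:=a(2a+1)/3,\qquad \rho:=8a/3-2 .
$$
Consider a Poisson process of Brownian excursions in $\HH$ with both ends
in $(-\infty,0)$, with intensity a suitable multiple of the excursion
measure. Its union $\Pi$ satisfies
$$
\P[\Pi\cap A=\emptyset]=\phi_A'(0)^w
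$$
for every compact $A\subset\overline\HH\setminus(-\infty,0]$ such that
$A\cup(0,\infty)$ is connected. Here $\phi_A$ maps the unbounded component
of $\HH\setminus A$ conformally onto $\HH$, with $\phi_A(z)/z\to1$ at
$\infty$. We call $\Pi$ a \emph{cloud of exponent $w$} attached to
$(-\infty,0)$. The right boundary of $\Pi\cup(-\infty,0]$ is an
$SLE_{8/3}(\rho)$ curve $\gamma$ from $0$ to $\infty$ with force point
$0^-$. It is simple and does not meet $(0,\infty)$, though it may touch
$(-\infty,0)$; see also \cite{IG}.

\section{Derivative $SLE_{8/3}(\rho)$ exponents}\label{sder}

Let $a,w,\rho,\gamma$ be as in (D). The Loewner maps $g_t$ of $\gamma$, its
driving function $W_t$ and its force point $O_t$ satisfy $W_0=O_0=0$ and
$$
\partial_tg_t(z)=\frac2{g_t(z)-W_t},\qquad
dO_t=\frac{2\,dt}{O_t-W_t},\qquad
dW_t=\sqrt{\tfrac83}\,d\mathsf B_t+\frac{\rho\,dt}{W_t-O_t},
$$
where $\mathsf B$ denotes a standard Brownian motion. Put
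$$
\Delta_t:=g_t(1)-O_t,\qquad Z_t:=(W_t-O_t)/\Delta_t\in[0,1).
$$
Then $\Delta_0=1$ and
$\partial_t\log\Delta_t=2/\bigl(\Delta_t^2Z_t(1-Z_t)\bigr)$, so $\Delta_t$
increases to $\infty$. Let $t(s)$ be the time at which $\Delta_t=e^s$.

The next estimate is the analogue of \cite[Theorem 3.1]{LSW3} with a
reflecting endpoint. Exponents of this type for $SLE_\kappa(\rho)$ go back
to Werner \cite{W1}. We give the proof in the form that we need.

\begin{theorem}\label{deriv}
Let $\lambda:=4a^2/3$. There is a constant $C=C(a)$ such that for all
$s\ge0$,
$$
e^{-\lambda s}\le\E\bigl[g_{t(s)}'(1)^w\bigr]\le Ce^{-\lambda s}.
$$
\end{theorem}

\begin{proof}
Set $Y_s:=Z_{t(s)}$. The equations above give $Y_0=0$ and
\begin{gather*}
dY_s=\sqrt{\tfrac43Y_s(1-Y_s)}\,d\mathsf B_s
+\Bigl(\tfrac{4a}3(1-Y_s)-Y_s\Bigr)ds,\\
\partial_s\log g_{t(s)}'(1)=-Y_s/(1-Y_s).
\end{gather*}
Since $w=a(2a+1)/3$, the function $F(y):=(1-y)^a$ satisfies
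$$
\tfrac23y(1-y)F''+\Bigl(\tfrac{4a}3(1-y)-y\Bigr)F'-\frac{wy}{1-y}F
=-\lambda F .
$$
Hence $M_s:=e^{\lambda s}g_{t(s)}'(1)^wF(Y_s)$ is a positive local
martingale with $M_0=1$. It is bounded by $e^{\lambda s}$, and so is a
martingale. Let $\widehat\E$ denote expectation for the law weighted by
$M$. Then
$$
\E\bigl[g_{t(s)}'(1)^w\bigr]
=e^{-\lambda s}\,\widehat\E\bigl[(1-Y_s)^{-a}\bigr],
$$
which gives the lower bound.

By Girsanov's theorem, the drift of $Y$ under the weighted law is
$\frac{4a}3(1-Y)-(1+\frac{4a}3)Y$. This diffusion has an invariant density
proportional to $y^{2a-1}(1-y)^{2a+1/2}$. Since $Y_0=0$, the comparison
theorem for one-dimensional diffusions shows that $Y_s$ is stochastically
smaller than the invariant law. The increasing function $(1-y)^{-a}$ is
integrable for that law, and the upper bound follows.
\end{proof}

From now on, we take
\begin{equation}\label{values}
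w=\frac5{16},\qquad a=\frac{\sqrt{34}-2}8,\qquad
\lambda=\frac{19-2\sqrt{34}}{24},
\end{equation}
and work in the half-disk $\D^+:=\D\cap\HH$. The map
$T(z):=-(1-z)^2/(4z)$ sends $\D^+$ conformally onto $\HH$. It takes $(0,1)$
to $(-\infty,0)$ and $(-1,0)$ to $(1,\infty)$.

Let $\Pi_1$ and $\Pi_2$ be independent clouds of exponent $5/16$ in $\D^+$,
attached to $(0,1)$ and to $(-1,0)$ respectively, and independent of
$\eta_1,\eta_2$. Let $\gamma$ now denote the boundary curve of $\Pi_1$,
running from $1$ to $0$.

\begin{lemma}\label{clouds}
We have $\P[\gamma^r\cap\Pi_2=\emptyset]\asymp r^\lambda$.
\end{lemma}

\begin{proof}
Apply $T$, and let $\tau$ be the Loewner time at which $\gamma^r$ ends. By
(D), the probability equals $\E[g_\tau'(1)^w]$. The number $\Delta_t$ is the
length of the interval which corresponds under $g_t$ to the union of
$[0,1]$ with the hull at time $t$. By Schwarz reflection and the Koebe
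estimates, it is comparable to the diameter of this union. Thus
$c/r\le\Delta_\tau\le C/r$. Since $g_t'(1)$ decreases in $t$, the lemma
follows from Theorem \ref{deriv}.
\end{proof}

\section{Estimates for stopped curves}\label{sstop}

Formula \eqref{rest} concerns a complete curve, whereas $\ev_G(r)$ concerns
stopped curves. The following lemma allows us to pass from one to the other.
Its second assertion is also a special case of results of Field and
Lawler \cite{FL}.

\begin{lemma}\label{complete}
There is an absolute constant $K>2$ with the following property. Let $\eta$
be radial \SLE, let $r<1/K$, and condition on $\eta^r$. A Brownian
excursion in $D:=\D\setminus\eta^r$ from the tip of $\eta^r$ to $0$ stays in
$B_{Kr}$ with probability at least $1/2$. The same is true of the remaining
part of $\eta$.
\end{lemma}

\begin{proof}
Let $D'$ be the component of $D\cap B_{Kr}$ containing $0$. Let $u$ and
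$u'$ be the Green functions of $D$ and $D'$ with pole at $0$, normalized to
be $\log(1/|z|)+O(1)$ there. Since $B_r\subset D$, we have $u\ge\log2$ on
$\overline B_{r/2}$. The Koebe estimates give $u\le C$ on $\partial B_r$.
The Beurling estimate then gives $u\le CK^{-1/2}$ on $\partial B_{Kr}$.

Start a Brownian motion at $z$, where $r/2<|z|<r$, and run it until it
leaves the annulus $\{r/2<|\cdot|<2r\}$. Inverting, in the circle
$\partial B_r$, the part of the path after its last visit to that circle
preserves the law of the path up to parametrization. This operation turns
a path which stays in $D$ and ends on $\partial B_{2r}$ into one which stays
in $D$ and ends on $\partial B_{r/2}$. Consequently,
$$
\P_z[\text{reach }\partial B_{Kr}\text{ within }D]
\le2\,\P_z[\text{reach }\partial B_{r/2}\text{ within }D]
\le\frac{2u(z)}{\log2}.
$$
It follows that $u(z)-u'(z)\le CK^{-1/2}u(z)$. For large $K$, the limit $J$
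of $u'/u$ at the tip is therefore at least $1/2$. This limit is the
probability that the excursion stays in $D'$. By \eqref{rest} and
conformal invariance, the corresponding probability for $\eta$ is at least
$J^{5/8}\ge1/2$.
\end{proof}

In particular, if $A$ is a closed set disjoint from $B_{Kr}$, then
\begin{equation}\label{finish}
\P[\eta^r\cap A=\emptyset]\le2\,\P[\eta\cap A=\emptyset].
\end{equation}
Thus $\P[\ev(r)]$ lies between $\P[\eta_1\cap\eta_2^r=\emptyset]$ and
$2\P[\eta_1\cap\eta_2^{Kr}=\emptyset]$. By \eqref{koebe}, the curve $\eta_2$
reaches $\partial B_r$ at Loewner time $\log(1/r)+O(1)$. Since
$\frac9{16}-\frac5{48}=\frac{11}{24}$, (A) and (B) give the known estimate
\begin{equation}\label{two}
\P[\ev(r)]\asymp r^{11/24}\,|x_1-x_2|^{3/4}.
\end{equation}
Here the constants are absolute, and $r$ is smaller than an absolute
constant.

The next lemma removes the second scale $\epsilon$ from the problem.

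\begin{lemma}\label{scales}
There is an absolute constant $L$ such that for every finite set $G$ of
linear isometries containing the identity, and for $0<\epsilon\le r$,
$$
c\,r^{-11/24}f_G(r/L)\le\P\bigl[\ev_G(r)\bigm|\ev(\epsilon)\bigr]
\le C\,r^{-11/24}f_G(r).
$$
\end{lemma}

\begin{proof}
Let $L\ge K$ be large, and suppose first that $\epsilon\le r/L$. Condition
on a pair of disjoint curves $\eta_1^r,\eta_2^r$. Let $\mathcal H$ be the
event that the whole continuation of each $\eta_j$ avoids $\eta_{3-j}^r$,
and let $h$ be its conditional probability. By Lemma \ref{complete} at
radius $\epsilon$, the conditional probabilities of $\ev(\epsilon)$ and
of $\ev(\epsilon)\cap\mathcal H$ differ by a factor of at most $4$.

Let $\psi:=\Phi_{\eta_1^r\cup\eta_2^r}$, and let $y_1,y_2$ be the images of
the two tips. By (A), given $\mathcal H$, the images under $\psi$ of the
continuations are independent radial \SLE\ curves from $y_1$ and $y_2$.
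The Koebe and Schwarz estimates give
$B_{\epsilon/(16r)}\subset\psi(B_\epsilon)\subset B_{\epsilon/r}$. Hence, by
\eqref{two},
$$
\P\bigl[\ev(\epsilon)\bigm|\eta_1^r,\eta_2^r\bigr]
\asymp h\,|y_1-y_2|^{3/4}(\epsilon/r)^{11/24}.
$$
Compare this with the case $\epsilon=r/L$, and integrate over $\ev_G(r)$.
We obtain
$$
\P[\ev_G(r)\cap\ev(\epsilon)]
\asymp(\epsilon/r)^{11/24}\,\P[\ev_G(r)\cap\ev(r/L)].
$$
The last probability lies between $f_G(r/L)$ and $f_G(r)$. When
$r/L\le\epsilon\le r$, so does $\P[\ev_G(r)\cap\ev(\epsilon)]$ itself. In
both cases, the lemma follows on dividing by
$\P[\ev(\epsilon)]\asymp\epsilon^{11/24}$.
\end{proof}

\section{The universality argument}\label{suniv}

We begin with a single reflection. After a rotation, we may assume that it
is complex conjugation. Let $R$ be the group that it generates, so that $RA$
is the union of a set $A$ and its mirror image. Suppose that
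$x_1\notin Rx_2$. By symmetry, we may assume that
$$
x_j=e^{it_j},\qquad 0\le t_1<t_2\le\pi .
$$
Set $S_1:=[0,1]$, $S_2:=[-1,0]$, and
$$
I_1:=\{e^{it}:|t|\le t_1\},\qquad
I_2:=\{e^{it}:t_2\le t\le2\pi-t_2\}.
$$
Let $N_j$ be the closed $\delta$-neighborhood of $I_j$ in $\overline\D$. We
fix $\delta$ so small that $N_j$ is disjoint from $N_{3-j}\cup S_{3-j}$ for
$j=1,2$.

The following lemma is the main step. It says that, with respect to
symmetric obstacles, $\eta_j$ behaves like the cloud $\Pi_j$.

\begin{lemma}\label{fold}
Let $j\in\{1,2\}$, let $A=RA$ be an obstacle disjoint from $S_j\cup I_j$,
and let $d:=\dist(0,A)$. Then
$$
\P[\eta_j\cap A=\emptyset]\le C\,d^{5/24}\,\P[\Pi_j\cap A=\emptyset].
$$
If also $A\cap N_j=\emptyset$, then
$$
\P[\eta_j\cap A=\emptyset]\ge c\,d^{5/24}\,\P[\Pi_j\cap A=\emptyset].
$$
The constants do not depend on $A$.
\end{lemma}

\begin{proof}
It suffices to treat $j=1$. The map $\Phi:=\Phi_A$ commutes with conjugation
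and fixes $0$ and $1$. It sends $D_A\cap\HH$ onto $\D^+$. The map
$\phi:=T\circ\Phi\circ T^{-1}$ satisfies $\phi(z)/z\to1/\Phi'(0)$ at
$\infty$. Since $T$ has a double zero at $1$, we have
$\phi'(0)=\Phi'(1)^2$. So (D) gives
$$
\P[\Pi_1\cap A=\emptyset]=\Phi'(0)^{5/16}\,\Phi'(1)^{5/8}.
$$
Comparing with \eqref{rest}, we find
\begin{equation}\label{exact}
\P[\eta_1\cap A=\emptyset]
=\Phi'(0)^{-5/24}\left(\frac{|\Phi'(x_1)|}{\Phi'(1)}\right)^{5/8}
\P[\Pi_1\cap A=\emptyset].
\end{equation}
By \eqref{koebe}, it remains to estimate the ratio in parentheses.

Let $\Psi:=\Phi^{-1}$. The function $-\log|\Psi(z)/z|$ is harmonic and
non-negative in $\D$. It is therefore the Poisson integral of a measure
$\nu$ on $\partial\D$. This measure is invariant under conjugation and
vanishes near the arc $\Phi(I_1)$. Taking normal derivatives on that arc
gives
$$
|\Psi'(e^{it})|=1+\int\frac{\nu(dv)}{2\sin^2\bigl((v-t)/2\bigr)}.
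$$
The right side is an even convex function of $t$ on the arc, so it is
smallest at $t=0$. Thus $|\Phi'(x_1)|\le\Phi'(1)$, which proves the upper
bound.

If $A\cap N_1=\emptyset$, then $\Phi$ extends by Schwarz reflection to a
univalent map on a fixed connected neighborhood of $I_1$. The distortion
theorem gives $|\Phi'(x_1)|\ge c\,\Phi'(1)$, which proves the lower bound.
\end{proof}

\begin{lemma}\label{mirror}
We have $f_R(r)\asymp r^{\lambda+5/12}$, with $\lambda$ as in
\eqref{values}.
\end{lemma}

\begin{proof}
We first prove the upper bound. Fold both stopped curves into the closed
upper half of the annulus $\{r\le|z|\le1\}$. On $\ev_R(r)$, the folded
curves are disjoint. A path in this half-annulus from $x_2$ to $[r,1]$
meets every path from $x_1$ to the inner semicircle. Hence
$\eta_2^r\cap S_1=\emptyset$ on $\ev_R(r)$. Now
\begin{align*}
f_R(r)
&\le2\,\P\bigl[\eta_1\cap R\eta_2^{Kr}=\emptyset,\
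\eta_2^{Kr}\cap S_1=\emptyset\bigr]\\
&\le Cr^{5/24}\,\P\bigl[(\Pi_1\cup S_1)\cap R\eta_2^{Kr}=\emptyset\bigr]\\
&\le Cr^{5/24}\,\P\bigl[R\gamma^{K^2r}\cap\eta_2=\emptyset\bigr]\\
&\le Cr^{5/12}\,\P\bigl[\gamma^{K^2r}\cap\Pi_2=\emptyset\bigr].
\end{align*}
In the first two lines, we condition on $\eta_2$ and apply \eqref{finish}
and Lemma \ref{fold} to $\eta_1$. In the last two, we use
$\gamma\subset\Pi_1\cup S_1$, condition on $\Pi_1$, and apply the same two
results to $\eta_2$. Note that $R\gamma^{K^2r}$ is an obstacle disjoint from
$S_2\cup I_2$. Lemma \ref{clouds} now gives the upper bound.

For the lower bound, we reverse these steps, using the Poissonian structure
of the clouds in place of \eqref{finish}. Let $\Pi_j^r$ be the union of the
excursions of $\Pi_j$ which do not meet $\overline B_r$. Let
$\mathcal O_j(r)$ be the event that no excursion of $\Pi_j$ meets both
$\overline B_r$ and $\{|z|\ge2r\}$. This event is independent of $\Pi_j^r$.
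The excursions that it forbids have total intensity bounded uniformly in
$r$, by comparison with the scale-invariant excursion measure in $\HH$. Thus
$\P[\mathcal O_j(r)]\ge c$.

Suppose that $\gamma^{r/2}\cap\Pi_2=\emptyset$. The curve $\gamma^{r/2}$
crosses the half-annulus $\D^+\setminus\overline B_{r/2}$, and the
excursions in $\Pi_2^{r/2}$ lie strictly on the side of it adjacent to the
negative axis. The excursions in $\Pi_1^{r/2}$ cannot enter that side, since
they start on the positive axis and do not cross $\gamma$. Hence
$\Pi_1^{r/2}\cap\Pi_2^{r/2}=\emptyset$. By Lemma \ref{clouds} and
independence,
$$
\P[\Pi_1^r\cap\Pi_2=\emptyset]
\ge\P[\Pi_1^{r/2}\cap\Pi_2^{r/2}=\emptyset]\;\P[\mathcal O_2(r/2)]
\ge c\,r^\lambda .
$$
The event on the left is decreasing in the two Poisson processes. So are
the events $\{\Pi_1\cap N_2=\emptyset\}$ and $\{\Pi_2\cap N_1=\emptyset\}$,
which have positive probability by (D). Consider the symmetric obstacle
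$$
A:=R\Pi_1^r\cup[r,1]\cup N_1 .
$$
It is at distance $r$ from $0$ and is disjoint from $S_2$. Harris'
inequality gives
$$
\P[\Pi_2\cap A=\emptyset,\ A\cap N_2=\emptyset]\ge c\,r^\lambda .
$$
Conditioning on $\Pi_1$ and using the lower bound in Lemma \ref{fold}, we
get $\P[\eta_2\cap A=\emptyset]\ge c\,r^{\lambda+5/24}$.

This last event is independent of $\mathcal O_1(r)$. When both occur, the
obstacle $R\eta_2^{2r}$ is disjoint from $\Pi_1\cup S_1\cup N_1$. We
condition on $\eta_2$ and use the lower bound in Lemma \ref{fold} again, to
obtain
$$
f_R(2r)\ge\P[\eta_1\cap R\eta_2^{2r}=\emptyset]\ge c\,r^{\lambda+5/12}.
$$
This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $G$ contains a reflection, assume that conjugation belongs to $G$, and
set $H:=R$. Otherwise, let $H$ be the trivial group. Put $\omega(z):=z^n$.
Two points are in the same $G$-orbit exactly when their images under
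$\omega$ are in the same $H$-orbit.

For independent random curves $\alpha,\alpha'$ from $\partial\D$ to $0$,
define
$$
U(\alpha,\alpha';d):=\P[\alpha^d\cap H(\alpha')^d=\emptyset],\qquad
V(\alpha,\alpha';d):=\P[\alpha\cap H(\alpha')^d=\emptyset].
$$
Then $U$ is symmetric in the two curves, and
$f_G(r)=U(\omega(\eta_1),\omega(\eta_2);r^n)$. Let
$\widehat\eta_1,\widehat\eta_2$ be further independent radial \SLE\ curves,
from $x_1^n$ and $x_2^n$. If $\alpha$ is $\omega(\eta_j)$ or
$\widehat\eta_j$, then \eqref{finish} shows that
\begin{equation}\label{UV}
V(\alpha,\alpha';d)\le U(\alpha,\alpha';d)\le2V(\alpha,\alpha';K^nd).
\end{equation}

Let $A$ be an obstacle with $\dist(0,A)=d$. The normalized conformal map
of the obstacle $\omega^{-1}(A)$ is $z\mapsto\Phi_A(z^n)^{1/n}$. Hence, by
\eqref{rest} and \eqref{koebe},
$$
\P[\omega(\eta_j)\cap A=\emptyset]
=\Phi_A'(0)^{\frac5{48n}}\,|\Phi_A'(x_j^n)|^{5/8}
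\asymp d^{\frac5{48}(1-\frac1n)}\,\P[\widehat\eta_j\cap A=\emptyset].
$$
Conditioning on $\alpha'$, we deduce that
$$
V(\omega(\eta_j),\alpha';d)
\asymp d^{\frac5{48}(1-\frac1n)}\,V(\widehat\eta_j,\alpha';d).
$$
By \eqref{UV}, the same upper and lower bounds hold for $U$, with $d$
changed by a constant factor on the right side. Since $U$ is symmetric, we
can replace first $\omega(\eta_1)$ and then $\omega(\eta_2)$ in this way.

By \eqref{two}, Lemma \ref{mirror} and \eqref{values}, we have
$U(\widehat\eta_1,\widehat\eta_2;d)\asymp d^{\,\sigma-5/24}$, where
$$
\sigma=\frac23\ \text{ if $H$ is trivial},\qquad
\sigma=\lambda+\frac58=\frac{17-\sqrt{34}}{12}\ \text{ if }H=R .
$$
Therefore
$$
f_G(r)\asymp r^{5(n-1)/24}\,r^{n(\sigma-5/24)}=r^{n\sigma-5/24}.
$$
Lemma \ref{scales} gives $\zeta(G)=n\sigma-2/3$, as claimed.
\end{proof}

For a general rotation there is no quotient to work in, and we pass to the
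universal cover instead. Let $\eta$ be radial \SLE\ from $e^{ib}$, and write
$\eta=e^{i\beta}$, where $\beta$ is a curve in $\overline\HH$ starting at
$b$. Let $\beta^r$ be the lift of $\eta^r$. It ends at height $\log(1/r)$.
One half of the preceding comparison remains true when $n$ is not an
integer.

\begin{lemma}\label{cover}
Let $m>0$, and let $\widehat\eta$ be radial \SLE\ from $e^{imb}$. Let
$\alpha$ be a curve in $\overline\D\setminus\{e^{imb}\}$ which starts on
$\partial\D$ and is stopped on reaching the radius $(Kr)^m$. Then
$$
\P\bigl[e^{im\beta^r}\cap\alpha=\emptyset\bigr]
\le C\,r^{5(m-1)/48}\,\P[\widehat\eta\cap\alpha=\emptyset],
$$
where $C$ depends only on $m$.
\end{lemma}

\begin{proof}
We first compare $\beta$ with a chordal \SLE\ curve $\chi$ in $\HH$ from $b$
to $\infty$, by the usual restriction computation \cite{LSWr,La}. Let $g_t$
and $W_t$ be the Loewner maps and the driving function of $\chi$. Consider
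times $t$ at which $\chi[0,t]$ is disjoint from its translates by non-zero
multiples of $2\pi$. Let $\Phi_t$ be the normalized map of the obstacle
$e^{i\chi[0,t]}$, and put
$$
k_t:=\log\Phi_t'(0),\qquad
\widetilde g_t(z):=-i\log\Phi_t(e^{iz}),\qquad
h_t:=\widetilde g_t\circ g_t^{-1},
$$
with the logarithm chosen continuously from $\widetilde g_0(z)=z$.

The function $\Im g_t-\Im\widetilde g_t$ is bounded and harmonic off
$\chi[0,t]+2\pi\Z$, with boundary values $\Im g_t$. Hence
$\Im\widetilde g_t(z)/\Im g_t(z)$ is the probability that Brownian motion
from $z$, conditioned to go to $\infty$ in $\HH\setminus\chi[0,t]$, avoids
the translates. Letting $z$ tend to the tip, we see that $J_t:=h_t'(W_t)$ is
the same probability for the excursion from the tip. In particular,
$J_t\le1$.

The chordal and radial Loewner equations give $\partial_tk_t=J_t^2$ and
$$
\partial_th_t(z)=J_t^2\cot\frac{h_t(z)-h_t(W_t)}2-\frac{2h_t'(z)}{z-W_t}.
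$$
Expanding at $z=W_t$, we find at that point
$$
\partial_th_t=-3h_t'',\qquad
\partial_th_t'=\frac{(h_t'')^2}{2h_t'}-\frac43h_t'''-\frac16(h_t')^3 .
$$
Set $M_t:=e^{5k_t/48}J_t^{5/8}$. Since $d\langle W\rangle_t=\frac83\,dt$,
It\^o's formula gives
$$
\frac{dM_t}{M_t}=\frac58\,\frac{h_t''(W_t)}{J_t}\,dW_t,\qquad
d\bigl(h_t(W_t)\bigr)
=J_t\Bigl(dW_t-\frac53\,\frac{h_t''(W_t)}{J_t}\,dt\Bigr).
$$
By Girsanov's theorem, under the law weighted by $M$, the process
$h_t(W_t)$ is a Brownian motion of speed $8/3$ in the time $k_t$. That is,
$e^{i\chi}$ becomes radial \SLE.

Let $\tau$ be the time at which $\chi$ reaches the height $\log(1/r)$. Up
to that time, $M_t\le r^{-5/48}$ by \eqref{koebe}. Apply the weighting up to
the first of the following times: $\tau$, the time at which $\chi[0,t]$
comes within $1/\ell$ of a translate, and the time at which its diameter
reaches $\ell$. Then let $\ell\to\infty$. Almost surely, $\beta^r$ is compact
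and disjoint from its translates. It follows that the law of $\beta^r$ has
density $M_\tau$ with respect to the law of $\chi[0,\tau]$, where
$M_\tau:=0$ if $\chi[0,\tau]$ meets a translate.

Now let $A:=\{z\in\overline\HH:e^{imz}\in\alpha\}$. This is a countable
union of curves attached to $\R$, and its height is $\log(1/(Kr))$. Suppose
that $\chi[0,\tau]\cap A=\emptyset$ and $M_\tau>0$. The excursion from the
tip, conditioned to avoid the translates, projects under $z\mapsto e^{iz}$
to the excursion of Lemma \ref{complete}. It therefore avoids $A$ with
probability at least $1/2$. The unconditioned excursion thus avoids $A$ with
probability at least $J_\tau/2$, and (C) gives
$$
M_\tau\le r^{-5/48}J_\tau^{5/8}
\le2r^{-5/48}\,\P\bigl[\chi\cap A=\emptyset\bigm|\chi[0,\tau]\bigr].
$$
Taking expectations,
$\P[\beta^r\cap A=\emptyset]\le2r^{-5/48}\,\P[\chi\cap A=\emptyset]$.

Finally, the harmonic function argument used for $J_t$ shows that an
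excursion in $\HH$ from $b$ to $\infty$ avoids $A$ with probability
$|\Phi_\alpha'(e^{imb})|$. By (C), \eqref{rest} and \eqref{koebe},
$$
\P[\chi\cap A=\emptyset]
=\Phi_\alpha'(0)^{-5/48}\,\P[\widehat\eta\cap\alpha=\emptyset]
\le C\,r^{5m/48}\,\P[\widehat\eta\cap\alpha=\emptyset],
$$
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rot}]
Let $\beta_j$ be a lift of $\eta_j$, starting at $b_j$. The curves
$\beta_j^r$ are simple crossings of the strip
$\{0\le\Im z\le\log(1/r)\}$. On $\ev_G(r)$, the curve $\beta_1^r$ is
disjoint from $\beta_2^r+y$ for every $y\in\{0,\theta\}+2\pi\Z$. Let $y$ and
$y+v$ be the consecutive elements of this set for which
$b_2+y<b_1<b_2+y+v$. Then $v$ is $\theta$ or $2\pi-\theta$, so that
$$
m:=\frac{2\pi}v\ge\frac{2\pi}{2\pi-\theta}.
$$

Disjoint crossings of a strip are ordered in the same way as their starting
points. On $\ev_G(r)$, therefore, $\beta_2^r+y$ lies strictly to the left of
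$\beta_1^r$, which lies strictly to the left of $\beta_2^r+y+v$. In
particular, $\beta_2^r$ lies strictly to the left of $\beta_2^r+v$. By
translation and transitivity, $\beta_1^r$ is disjoint from
$\beta_2^r+y+v\Z$. In other words, the curves
$$
\alpha_1:=e^{im\beta_1},\qquad\alpha_2:=e^{im(\beta_2+y)},
$$
stopped at the radius $r^m$, are disjoint.

Let $\widehat\eta_1,\widehat\eta_2$ be further independent radial \SLE\
curves, with the same starting points as $\alpha_1,\alpha_2$. We apply Lemma
\ref{cover} first conditionally on $\alpha_2$, and then conditionally on
$\widehat\eta_1$. With $d:=(Kr)^m$ and $d':=(K^2r)^m$, this gives
\begin{align*}
f_G(r)&\le C\,r^{5(m-1)/48}\,
\P\bigl[\widehat\eta_1\cap\alpha_2^{d}=\emptyset\bigr]\\
&\le C\,r^{5(m-1)/24}\,
\P\bigl[\widehat\eta_1^{\,d'}\cap\widehat\eta_2=\emptyset\bigr]
\ \le\ C\,r^{2m/3-5/24},
\end{align*}
where the last step uses \eqref{two}. By Lemma \ref{scales},
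$\P[\ev_G(r)\mid\ev(\epsilon)]\le Cr^{2(m-1)/3}$. Since
$m-1\ge\theta/(2\pi-\theta)$, the theorem follows.
\end{proof}

\end{document}
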